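\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sX}{{\mathsf X}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Extinction asymptotics of the doubly nonlinear equation\\ below the mass conservation exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how solutions of $\rho_t=\Delta_p\rho^m$ in $\RR^n$ vanish when $1<p<n$ and $\frac{n-p}{np-n+p}\le m<\frac{n-p}{n(p-1)}$. Every non-negative solution with bounded, compactly supported initial data converges at its extinction time, uniformly in relative error, to a single self-similar solution. No symmetry is assumed. Inside the range the similarity exponent is anomalous, and the proof rests on a two-point maximum principle for the logarithmic slope of the solution. At the lower end point the equation is the $L^p$ analogue of the Yamabe flow. There we exclude bubbling without conformal invariance, and show that every finite energy solution converges to one Aubin--Talenti function at an algebraic rate.
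\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for the doubly nonlinear equation
\begin{equation}\label{dnl}
\frac{\partial\rho}{\partial t}=\Delta_p\rho^m:={\rm div}\left[|\nabla\rho^m|^{p-2}\nabla\rho^m\right]\quad(x\in\RR^n,\ t>0),\qquad \rho(0)=\rho_0\ge0,
\end{equation}
with $1<p<n$ and $m>0$. It reduces to the porous medium or fast diffusion equation if $p=2$, and to the $p$-Laplacian equation if $m=1$.

Above the exponent $m_c:=\frac{n-p}{n(p-1)}$, mass is preserved and integrable solutions are attracted by the Barenblatt solution, see \cite{Vaz}. Rates were found by Agueh \cite{Ag} when the entropy is displacement convex. Agueh, Blanchet and Carrillo \cite{ABC} took up the other exponents $m>m_c$, and left aside the case $m\le m_c$, where a substitute for the Barenblatt solution is needed. For $m=1$, convergence in relative error and its rate are studied in \cite{BSS,BCS}. The second of these papers also treats $m<m_c$, for solutions close to a Barenblatt-type profile of infinite mass.

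Solutions of finite mass behave quite differently when $m<m_c$. Bounded ones vanish at a finite time $T$, and no conservation law fixes the scale at which this happens.

When $p=2$, King \cite{Ki} predicted that extinction is described by a self-similar solution of the second kind, whose exponent solves a nonlinear eigenvalue problem. Peletier and Zhang \cite{PZ} constructed this solution, and Galaktionov and Peletier \cite{GP} proved convergence to it for radial data. Del Pino and S\'aez \cite{dPS} treated non-radial data for the single exponent $m=\frac{n-2}{n+2}$, at which \eqref{dnl} is the Yamabe flow on the sphere. Their proof, like that of Ye \cite{Ye}, uses conformal invariance. See \cite{KY} for rates.

When $p\ne2$, the self-similar solutions with $m=1$ were classified by Bidaut-V\'eron \cite{BV}. Existence and regularity for the analogue of the Yamabe flow in bounded domains are due to Kuusi, Misawa and Nakamura \cite{KMN}. We know of no published theorem on the extinction profile of finite mass solutions in $\RR^n$ for $p\neq 2$.

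Our aim is to find this profile, for all $1<p<n$ and without symmetry, in the range
\begin{equation}\label{range}
m_s:=\frac{n-p}{np-n+p}\le m<m_c .
\end{equation}
For the $p$-Laplacian equation this is the interval $\frac{2n}{n+2}\le p<\frac{2n}{n+1}$. We set
\[
k=\frac1m,\qquad r=k+1,\qquad\kappa=k-p+1,\qquad q=\frac p{p-1},\qquad\nu=\frac{n-p}{p-1},\qquad\gamma=\nu k-n=\nu\kappa-p .
\]
Then \eqref{range} reads $k<n\kappa/p\le r$, it implies $\gamma>0$, and $v=\rho^m$ solves
\begin{equation}\label{eqv}
\partial_tv^k=\Delta_pv .
\end{equation}
The rescaled function $w=\big(\frac\kappa k(T-t)\big)^{-1/\kappa}v$ solves, in the time $\tau=\frac k\kappa\log\frac T{T-t}$,
\begin{equation}\label{eqw}
\partial_\tau w^k=\Delta_pw+w^k .
\end{equation}
We prove the following two results.

\begin{theorem}[Extinction profile]\label{main}
Let $m$ satisfy \eqref{range}. There are an exponent $\beta\ge0$ and a positive decreasing function $\Phi$ on $[0,\infty)$, depending only on $n,p,m$, such that $R^\nu\Phi(R)$ has a finite positive limit as $R\to\infty$, the functions
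\begin{equation}\label{ss}
v_{a,x_0}(t,x)=\big(a^p(T-t)^{1+p\beta}\big)^{1/\kappa}\,\Phi\big(a(T-t)^\beta|x-x_0|\big)
\end{equation}
solve \eqref{eqv}, and the following holds. Assume that
\begin{equation}
\rho_0\ge0\ \text{is bounded, compactly supported and not identically zero,}\tag{H}
\end{equation}
and let $T$ be the extinction time of the solution $\rho$ of \eqref{dnl}. Then there exist $a>0$ and $x_0\in\RR^n$ such that
\[
\lim_{t\to T}\left\|\frac{\rho^m(t)}{v_{a,x_0}(t)}-1\right\|_{L^\infty(\RR^n)}=0 .
\]
If $m>m_s$, then $\beta>0$ and one can take $x_0=0$. If $m=m_s$, then $\beta=0$ and $\Phi$ is a multiple of $(1+R^q)^{-(n-p)/p}$.
\end{theorem}

\begin{theorem}[No bubbling at the Sobolev exponent]\label{crit}
Let $m=m_s$ and $0\le\rho_0\in L^{m+1}(\RR^n)$, $\rho_0\not\equiv0$. There exist an Aubin--Talenti solution $U$ of $-\Delta_pU=U^k$ and constants $C,c>0$ such that
\[
\|\nabla w-\nabla U\|_{L^p(\RR^n)}\le C(T-t)^c\qquad\text{for }T/2\le t<T .
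\]
\end{theorem}

The tool for $m=m_s$ is the energy and its production,
\[
\EE[w]=\frac1p\int|\nabla w|^p-\frac1r\int w^r,\qquad \II[w]=\int h^2w^r,\quad\text{where }-\Delta_pw=(1+h)w^k .
\]
We show that $\EE-\lim\EE\le C\,\II$ along the flow, even if $w$ is close to a sum of several bubbles. The use of such a one-sided inequality to rule out bubbling is due to Brendle \cite{Br} for the Yamabe flow; see also \cite{Re}. Near one bubble we argue in the spirit of \cite{FZ,LZ}; see also \cite{CG}. The new step is the passage to several bubbles. We cut the source $w^k$ along an almost optimal partition, so that the interactions never have to be computed.

For $m>m_s$ the energy only shows that the solution spreads. We study instead the slope $-x\cdot\nabla v/v$. For radial solutions it behaves like the solution of a bistable equation with stable states $0$ and $\nu$, and \eqref{ss} corresponds to a front. We build barriers modelled on those of Fife and McLeod \cite{FM}. We compare them with the non-radial solution by a two-point argument, of the kind used by Kruzhkov and by Andrews and Clutterbuck \cite{AC}. This needs only $C^{1,\alpha}$ bounds, and it replaces intersection counting, which is limited to radial solutions.

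Section~\ref{sec:apriori} collects a priori estimates. Section~\ref{sec:crit} treats $m=m_s$. For $m>m_s$, the self-similar solutions and the barriers are constructed in Section~\ref{sec:barriers}, and convergence is proved in Section~\ref{sec:stab}. The letters $c,C$ denote positive constants that may change from line to line. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$.

\section{A priori estimates}\label{sec:apriori}

By the solution of \eqref{dnl} we mean the usual weak solution, obtained as the increasing limit of solutions of Dirichlet problems in balls with truncated data. We use the following standard properties, see \cite{Vaz,BDGLS}.
\begin{enumerate}
\item[(P1)] The comparison principle holds, and $\|v(t)\|_b$ is non-increasing for $k\le b\le\infty$. The equation is invariant under $v\mapsto a\,v(R^pa^{-\kappa}t,Rx)$. Hence $t^{-1/\kappa}v$ is non-increasing in $t$ \cite{BC}, and $-\Delta_pv+\frac k{\kappa t}v^k\ge0$.
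\item[(P2)] $v\in C([0,\infty);L^r)$, $\ \frac kr\frac d{dt}\int v^r=-\int|\nabla v|^p$, and $\frac1p\frac d{dt}\int|\nabla v|^p\le-\frac{4k}{r^2}\int|\partial_tv^{r/2}|^2$ in distributions on $(0,\infty)$. For a.e.\ $t$, the function $\partial_tv^k$ is locally integrable. By its one-sided bound in (P1), equation \eqref{eqv} can be tested with any element of $D^{1,p}(\RR^n)$.
\item[(P3)] $T-t\lesssim\|v(t)\|_{n\kappa/p}^\kappa$, by the Sobolev inequality. If $v$ is bounded, $b\ge r$ and $b>n\kappa/p$, then $\|v(t+h)\|_\infty^{b-n\kappa/p}\lesssim h^{-n/p}\|v(t)\|_b^b$.
\item[(P4)] If $1/C\le v\le C$ on a cylinder, then $v$ and $\nabla v$ satisfy H\"older estimates on smaller cylinders with the same top. This follows from the H\"older estimate of \cite{DB} and the Schauder estimate of \cite{BDGLS}, applied to $v^k$. Both hold for all $p>1$. Where $\nabla v\neq0$, the solution is then smooth.
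\item[(P5)] If $v(t)\ge a$ on $B_R$, then $v\ge ca$ on $[t,t+cR^pa^\kappa]\times B_{R/2}$. Indeed, $(1-Ct)_+^{1/\kappa}(1-|x|^q)_+^2$ is a subsolution.
\item[(P6)] Under (H) we may and do assume, by scaling, that $\rho_0$ is supported in $B_1$. By Aleksandrov reflection, $v(t)$ is non-increasing along rays outside $B_1$, and $v(t,x')\le v(t,x)$ if $|x'|\ge|x|+2$.
\end{enumerate}
We also use the weak Harnack inequality \cite{Tr}: if $z\ge0$ and $-\Delta_pz+CR^{-p}z^{p-1}\ge0$ in a ball of radius $4R$, then the mean of $z^{p-1}$ over the concentric ball of radius $R$ is at most a constant times its infimum there.

\begin{lemma}[Energy/energy production]\label{energy}
The quotient $\QQ=\|\nabla v\|_p^p/\|v\|_r^p$ decreases to a limit $\QQ_\infty\geq 0$ as $t\to T$. Both $\int w^r$ and $\int|\nabla w|^p$ tend to $\QQ_\infty^{r/\kappa}$. For $t\ge T/2$,
\begin{equation}\label{diss}
h\ge-2,\qquad\frac{d\EE}{d\tau}\le-\frac1k\,\II,\qquad\|\partial_\tau w^{r/2}\|_2^2=\frac{r^2}{4k^2}\,\II .
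\end{equation}
In particular $\int^\infty\II\,d\tau<\infty$.
\end{lemma}

\begin{proof}
As in \cite{BH}, $\QQ$ is non-increasing by (P2) and the Cauchy--Schwarz inequality. Also $\frac d{dt}\|v\|_r^\kappa=-\frac\kappa k\QQ$, so $\|w\|_r^\kappa$ is the mean of $\QQ$ over $(t,T)$. Since $h=-k\,\partial_\tau\log w$, \eqref{diss} follows from (P1) and (P2).
\end{proof}

In the rest of this section we assume (H). For small $\eps>0$, the functions $\phi_\pm=|x|^{-\nu}(1\pm\eps R^\gamma|x|^{-\gamma})$ satisfy
\[
\pm\Delta_p\phi_\pm\ge c\,\eps R^\gamma\phi_\pm^k\qquad\text{for }|x|\ge R.
\]
This gives two comparison statements in $\{|x|\ge R\}$.
\begin{enumerate}
\item[(L)] If $t\ge T/2$, $v(t)\ge aR^{-\nu}$ on $\partial B_R$ and $a^\kappa\le c\eps R^\gamma$, then $v(t)\ge\frac a{1+\eps}|x|^{-\nu}$.
\item[(U)] If $v\le aR^{-\nu}$ on $[t',t]\times\partial B_R$, $v(t')\le b|x|^{-\nu}$ and $b^\kappa\le c\eps R^\gamma(t-t')$, then $v(t)\le\frac a{1-\eps}|x|^{-\nu}$.
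\end{enumerate}
For (L), use the elliptic inequality in (P1). For (U), use the supersolution $b(\cdot)\phi_-/(1-\eps)$, where $b(\cdot)^\kappa$ decreases at the rate $c\eps R^\gamma$ from $\max(a,b)^\kappa$ until it reaches $a^\kappa$.

From now on we write
\[
s=\log|x|,\qquad y=\log v,\qquad X_v=-\partial_sy=-x\cdot\nabla v/v,\qquad S(t)=\|v(t)\|_\infty .
\]

\begin{lemma}[Uniform $C^{1,\alpha}$ estimates]\label{ext}
The solution is positive for $0<t<T$. There are $R_0,\alpha,\theta_0>0$ with the following properties for $|x|\ge R_0$, uniformly in $0<t<T$. First,
\begin{equation}\label{upper}
v\le C|x|^{-\nu},\qquad|x|^pv^\kappa\le C\min(t,T-t).
\end{equation}
Next, $X_v$ is non-negative and bounded in $C^\alpha$ as a function of $s$ on each ray, and the oscillation of $y$ on the sphere $|x|=e^s$ is at most $Ce^{-s}$. Finally, for $t\ge T/2$ and $|x'|\ge|x|$,
\begin{equation}\label{slope}
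X_v\le\nu+Ce^{-\theta_0s},\qquad |x'|^\nu v(t,x')\ge c\,|x|^\nu v(t,x).
\end{equation}
\end{lemma}

\begin{proof}
Positivity follows from (P1) and the weak Harnack inequality. The first bound in \eqref{upper} holds because $\min(1,|x|^{-\nu})$ is $p$-superharmonic. The bound by $t$ follows by comparison with the solutions $C(t/(x\cdot e-1)^p)^{1/\kappa}$ in the half-spaces $x\cdot e>1$, $|e|=1$. The bound by $T-t$ follows from (P6) and (P5).

By (P1) and \eqref{upper}, $-\Delta_pv+C|x|^{-p}v^{p-1}\ge0$. So the weak Harnack inequality and (P6) make the values of $v(t)$ comparable on each large dyadic annulus. Fix $(t,x)$, and let $R=|x|$, $a=v(t,x)$. On $[t-cR^pa^\kappa,t]\times(B_{2R}\setminus B_{R/2})$ we have $v\gtrsim a$ by (P1). We also have $v\lesssim a$ there, since by (P6) and (P5) a much larger value would persist until time $t$. Now (P4) bounds $y(t,R\,\cdot)-\log a$ in $C^{1,\alpha}$ near the unit sphere. With (P6) this gives the oscillation bound.

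By (L) with $\eps=CR^{-\gamma}$, the function $y+\nu s$ is non-decreasing along rays up to an error $\eta=C(e^{-\gamma s}+e^{-s})$. The $C^\alpha$ bound then yields $X_v\le\nu+C\eta^{\alpha/(1+\alpha)}$.
\end{proof}

\begin{lemma}[From local to uniform convergence]\label{tails}
Let $v_*$ have the form \eqref{ss}, with $\beta\geq0$ and $\lim R^\nu\Phi(R)\in(0,\infty)$, and let $\ell(t)=(T-t)^{-\beta}$. Assume that
\begin{enumerate}
\item[(i)] $v/v_*\to1$ as $t\to T$, uniformly on $|x|\le D\ell(t)$, for every $D$;
\item[(ii)] $\sup\big\{|x|^pv^\kappa/(T-t):\ T/2\le t<T,\ |x|\ge D\ell(t)\big\}\to0$ as $D\to\infty$.
\end{enumerate}
Then $v/v_*\to1$ uniformly in $\RR^n$.
\end{lemma}

\begin{proof}
Let $R(t)=D\ell(t)$, and let $\eta$ be the supremum in (ii) plus $CD^{-\gamma}$. For $D$ large we claim that
\[
(|x|^\nu v(t,x))^\kappa\le2^{\kappa+1}\eta\,R(t)^\gamma(T-t)\qquad\text{for }|x|\ge R(t),\ t\ge T/2 .
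\]
For $t\le3T/4$ this follows from \eqref{upper}. It passes from $t'=T-2(T-t)$ to $t$ by (U), with $R=R(t)$ and a fixed $\eps$, since $\eta$ is small. This proves the claim. Fixing one such $D$, we obtain $(|x|^\nu v)^\kappa\le C\ell^\gamma(T-t)$ for $|x|\ge C\ell$.

Now let $\eps$ be arbitrarily small. For $D$ large depending on $\eps$, (U) applies with $t'=t-\eps(T-t)$ and $R=D\ell(t)$, and so does (L). The boundary values are given by (i). Hence $|v/v_*-1|\le C\eps$ for $|x|\ge D\ell(t)$ and $t$ near $T$.
\end{proof}

\begin{lemma}[Spreading]\label{spread}
Let $m>m_s$. There are sequences $t_0\to T$ and $L\to\infty$ such that
\[
L^pS(t_0)^\kappa\approx T-t_0,\qquad S\big(t_0-\tfrac12(T-t_0)\big)\lesssim S(t_0),\qquad\|\nabla y(t_0)\|_\infty\lesssim1/L .
\]
\end{lemma}

\begin{proof}
Here $pr/\kappa>n$, so the bound $w\lesssim|x|^{-p/\kappa}$ of \eqref{upper} belongs to $L^r$ at infinity. Suppose that $\QQ_\infty>0$. Then $w$ is bounded for large $\tau$ by (P3), and locally bounded below by the weak Harnack inequality. By (P4) and Lemma~\ref{energy}, a sequence of time translates of $w$ converges to a positive solution of $-\Delta_pU=U^k$ in $\RR^n$. There is no such solution for $p-1<k<\frac{np}{n-p}-1$ \cite{SZ}. Hence $\|w\|_r\to0$.

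By (P3) and interpolation between $L^k$ and $L^r$, we have $\|v(t)\|_r\ge c(T-t)^C$. So there is a sequence $d\to0$ with $\|v(T-2d)\|_r\lesssim\|v(T-d)\|_r$. Put $t_0=T-d$, and define $L\to\infty$ by $\int w^r=L^{n-pr/\kappa}$ at that time. By (P3), $S(T-\frac32d)\lesssim(d/L^p)^{1/\kappa}$. By \eqref{upper}, half of $\int w^r$ is carried by $B_{CL}$. Therefore $v(t_0)\gtrsim(d/L^p)^{1/\kappa}$ on a set of measure $cL^n$, and then on a ball $B_{cL}$ by (P6). The gradient bound follows from (P1) and (P4) on half of this ball, and from Lemma~\ref{ext} elsewhere.
\end{proof}

\section{Convergence at the Sobolev exponent}\label{sec:crit}

In this section $m=m_s$, so that $r=\frac{np}{n-p}=\frac{n\kappa}p$. The positive solutions of $-\Delta_pU=U^k$ in $D^{1,p}$ are the translates and dilates of one Aubin--Talenti function \cite{DMMS,Ve,Sc}. We call them bubbles, and write $E_0=\EE[U]$.

We use Struwe's decomposition in the following form, see \cite{MW} and \cite[Section 3]{ACG}. Let $V_j\ge0$ be bounded in $D^{1,p}$, with $\Delta_pV_j+V_j^k\to0$ in the dual space. Then, along a subsequence, $V_j-\sum_{i=1}^lU_j^i\to0$ in $D^{1,p}$ and $\EE[V_j]\to lE_0$, where $l\ge0$ and the $U_j^i$ are bubbles with $\|\min(U_j^i,U_j^{i'})\|_r\to0$ for $i\ne i'$.

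For $0\le f\in L^{r'}$, where $r'=r/k$, let $Gf\in D^{1,p}$ solve $-\Delta_p(Gf)=f$. The map $G$ preserves order and is uniformly continuous on bounded sets. Set
\begin{gather*}
\WW[f]=\frac1q\int fGf=\max_z\Big(\int fz-\frac1p\int|\nabla z|^p\Big),\qquad\JJ[f]=\frac1{r'}\int f^{r'}-\WW[f],\\
\Theta(u,z)=(u^{r/2}-z^{r/2})^2\approx(u+z)^{r-2}(u-z)^2,\qquad d(u,z)=\int\Theta(u,z),\\
\DD[f]=d(f^{1/k},Gf),\qquad\BB(V,\varphi)=\int(|\nabla V|+|\nabla\varphi|)^{p-2}|\nabla\varphi|^2 .
\end{gather*}
For $V=Gf$ and $z\in D^{1,p}$, the usual convexity inequalities for powers give
\begin{equation}\label{conv}
\BB(V,z-V)\approx\langle-\Delta_pz-f,z-V\rangle\approx\WW[f]-\int fz+\frac1p\int|\nabla z|^p,\qquad\JJ[f]-\EE[V]\approx\DD[f].
\end{equation}
If $f_j$ is bounded and $\DD[f_j]\to0$, then $f_j-(Gf_j)^k\to0$ in $L^{r'}$, so Struwe's decomposition applies to $Gf_j$.

\begin{lemma}[Hardy--Poincar\'e type inequalities]\label{hardy}
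Let $V=Gf>0$, $\varphi\in D^{1,p}$, $\vartheta=\min(|\varphi|/V,1)$ and $\eta\in(0,1)$. Then
\[
\int(fV+|\nabla V|^p)\,\vartheta^2\le C\,\BB(V,\varphi),\qquad\int_{\{|\varphi|>\eta V\}}|\varphi|^r\le C_\eta\,\BB(V,\varphi)^{r/p}.
\]
\end{lemma}

\begin{proof}
Write $a=|\nabla V|$, $b=|\nabla\varphi|$ and $e=(a+b)^{p-2}b^2$. Comparing $b$ with $a$ and with a multiple of $\vartheta a$, one finds for all $\vartheta\in[0,1]$ and $\eps>0$
\begin{equation}\label{young}
\vartheta a^{p-1}b\le\eps\vartheta^2a^p+C_\eps e,\qquad\vartheta a^{p-1}b\le C_\eps\vartheta^2a^p+\eps e,\qquad b^p\lesssim a^p+e .
\end{equation}
Test $-\Delta_pV\ge0$ with $\psi=(|\varphi|-\eta V/2)_+$. This gives $\frac\eta2\int_{\{\psi>0\}}a^p\le\int_{\{\psi>0\}}a^{p-1}b$, and so $\int_{\{\psi>0\}}(a^p+b^p)\le C_\eta\BB$. The Sobolev inequality for $\psi$ yields the second assertion. Testing with $V\vartheta^2$ gives
\[
\int fV\vartheta^2+\int_{\{\vartheta<1\}}\vartheta^2a^p\le2\int_{\{\vartheta<1\}}\vartheta a^{p-1}b+\int_{\{\vartheta=1\}}a^p .
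\]
The last integral has just been bounded, and \eqref{young} yields the first assertion.
\end{proof}

\begin{lemma}[One bubble]\label{one}
If $Gf$ is close enough to a bubble in $D^{1,p}$, then $\JJ[f]\le E_0+C\DD[f]$.
\end{lemma}

\begin{proof}
Let $z=Gf$ and $u=f^{1/k}$. Fix a radial bubble $U$, and functions $\chi_0,\dots,\chi_n\in C_c^\infty$ dual to $\psi_0=x\cdot\nabla U+\frac nrU$ and $\psi_i=\partial_iU$. By the inverse function theorem, we may translate and dilate $z$ so that $\varphi=z-U$ is small and $\int\varphi\chi_i=0$ for all $i$. Put $\eps^2=\BB(U,\varphi)$. By \eqref{conv} and the convexity of $z^r$, we have $\JJ[f]-E_0\lesssim\DD[f]+\eps^2$. It is therefore enough to exclude a sequence with $0<\eps\to0$ and $\DD[f]=o(\eps^2)$.

\emph{Step 1: the linearised equation.} Lemma~\ref{hardy} gives $d(z,U)\lesssim\eps^2$. So $\varphi/\eps$ is bounded in $L^{\min(2,r)}_{\rm loc}(\RR^n)$, and its gradient is bounded in $L^{\min(2,p)}_{\rm loc}(\RR^n\setminus\{0\})$. A subsequence converges a.e.\ and in $L^1_{\rm loc}(\RR^n)$ to some $\psi$. By lower semicontinuity,
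\[
\int U^{k-1}\psi^2+\int|\nabla U|^{p-2}|\nabla\psi|^2<\infty.
\]
On compact sets, Taylor's formula gives
\[
f-U^k=kU^{k-1}\varphi+O\big(\Theta(u,z)^{1/2}+\Theta(u,z)+\Theta(z,U)\big).
\]
On compact sets avoiding the origin, the error in linearising $|\nabla z|^{p-2}\nabla z$ is at most a constant times the integrand of $\BB(U,\varphi)$. Hence $\psi$ solves the linearisation of $\Delta_pU+U^k=0$, against all test functions that are constant near the origin.

\emph{Step 2: $\psi=0$.} This is the non-degeneracy of the bubble \cite{PV}, which we check in the present class. Expand $\psi$ in spherical harmonics, and write $R=|x|$. A coefficient $\phi$ of degree $j\ge1$ satisfies $\int|U'|^{p-2}\phi^2R^{n-3}dR<\infty$, so it can be cut off at $0$ and at $\infty$ and used as a test function. Since $U'<0$ solves the equation of degree one, we get
\[
\int\Big[(p-1)|U'|^p\big|(\phi/U')'\big|^2+(j-1)(j+n-1)|U'|^{p-2}\phi^2R^{-2}\Big]R^{n-1}dR=0 .
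\]
For $j=0$, the weak formulation shows that the flux $R^{n-1}|U'|^{p-2}\phi'$ tends to $0$ at the origin. The flux of $\psi_0$ is $O(R^n)$, and $R^n\phi\to0$ along a sequence. So the weighted Wronskian of $\phi$ and $\psi_0$, which is constant, vanishes. Thus $\psi$ lies in the span of the $\psi_i$, and $\psi=0$ by orthogonality.

\emph{Step 3: $d(z,U)=o(\eps^2)$.} By Lemma~\ref{hardy}, the set $\{|\varphi|>U/2\}$ contributes $O(\eps^{2r/p})$. By the same lemma, the rest of the exterior of a large ball contributes an arbitrarily small multiple of $\eps^2$, since $U^r/|\nabla U|^p\to0$ at infinity. It remains to show that $\vartheta^2/\eps^2\to0$ in $L^1_{\rm loc}$, where now $\vartheta=\min(|\varphi|,1)$. On bounded sets $|x|\approx|\nabla U|^{p-1}$. So \eqref{young} gives, for $\eta>0$ and bounded $R$,
\[
\int_{B_R}|x|\,|\nabla\vartheta^2|\le(\eta+C_\eta R^q)\,\eps^2 .
\]
Hence $\vartheta^2/\eps^2$ is bounded in $W^{1,1}_{\rm loc}(\RR^n\setminus\{0\})$, and it tends to $0$ in $L^1_{\rm loc}(\RR^n\setminus\{0\})$. If $\chi\in C_c^\infty(B_R)$ is a cut-off function equal to $1$ near $0$, then
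\[
n\int\chi\vartheta^2=-\int\vartheta^2\,x\cdot\nabla\chi-\int\chi\,x\cdot\nabla\vartheta^2\le(o(1)+\eta+C_\eta R^q)\,\eps^2.
\]
Choosing $\eta$ and then $R$ small completes the step.

Finally \eqref{conv} gives $\eps^2\lesssim\int(u^k-U^k)(z-U)\lesssim\DD[f]+d(z,U)=o(\eps^2)$, a contradiction.
\end{proof}

\begin{proposition}[Any number of bubbles]\label{many}
For every $M>0$ and every integer $l\ge1$ there is $C$ such that
\[
\JJ[f]\le lE_0+C\,\DD[f]\qquad\text{whenever }f\ge0,\quad\|f\|_{r'}\le M,\quad\JJ[f]\le(l+\tfrac12)E_0 .
\]
\end{proposition}

\begin{proof}
Otherwise there is such a sequence with $\JJ[f_j]-lE_0>j\,\DD[f_j]$. We drop the index and write $V=Gf$, $u=f^{1/k}$, $\DD=\DD[f]$. Then $\DD\to0$, and $\DD>0$ because $V$ cannot be zero or a bubble. By Struwe's decomposition, $V=\sum_{i=1}^lU^i+o(1)$ with exactly $l$ bubbles. By Lemma~\ref{one}, $l\ge2$.

To a measurable partition $\Omega=(\Omega_1,\dots,\Omega_l)$ of $\RR^n$ we associate
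\[
f_i=f1_{\Omega_i},\qquad z_i=Gf_i\le V,\qquad z=\max_iz_i,\qquad\hat z=\sum_iz_i1_{\Omega_i}.
\]
Let $z_\flat$ be the pointwise second largest of the $z_i$. The interaction of the partition is
\begin{equation}\label{inter}
\Gamma:=\sum_i\JJ[f_i]-\JJ[f]=\WW[f]-\sum_i\WW[f_i]=\frac1q\int f(V-\hat z)\geq0.
\end{equation}
We have $\sum\WW[f_i]=\int f\hat z-\frac1p\sum\int|\nabla z_i|^p$ and $\sum|\nabla z_i|^p\ge|\nabla z|^p+|\nabla z_\flat|^p$. So \eqref{conv} gives
\begin{equation}\label{inter2}
\BB(V,z-V)+\int|\nabla z_\flat|^p\lesssim\Gamma .
\end{equation}

\noindent{\bf Claim 1:} \emph{The partition can be chosen so that $z_i-U^i\to0$ in $D^{1,p}$, $\Gamma\to0$ and $\int f(z-\hat z)\le\DD$.}

Call $\Omega$ admissible if $\|z_i-U^i\|_r\le\frac12\|U^i\|_r$ for all $i$. The partition according to the largest $U^i$ satisfies $f_i-(U^i)^k\to0$ in $L^{r'}$. It is thus admissible, with $\Gamma\to0$. Take an admissible $\Omega$ whose interaction is within $\DD$ of the infimum over admissible partitions. Let $\Omega'$ be a partition with $z_i=z$ on $\Omega_i'$. Using $z_i$ as a competitor in $\WW[f1_{\Omega_i'}]$, we find that its interaction satisfies
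\[
\Gamma'\le\Gamma-\int f(z-\hat z).
\]

We check that $\Omega'$ is admissible. Translate and dilate so that $U^i$ is a fixed bubble. Admissibility of $\Omega$ gives $z_i\geq c$ on a subset of measure $c$ of a fixed ball. By the weak Harnack inequality, $z_i$ is bounded below on each compact set. Outside $\Omega_i'$ we have $z_i\le z_\flat$, and $z_\flat\to0$ in $L^r$ by \eqref{inter2}. Hence $\int_{\RR^n\setminus\Omega_i'}(U^i)^r\to0$ for each $i$. It follows that $f1_{\Omega_i'}-(U^i)^k\to0$ in $L^{r'}$, and $\Omega'$ is admissible.

Therefore $\int f(z-\hat z)\le\DD$. The partition $\Omega'$ is also within $\DD$ of the infimum, so the same conclusion applies to it. It has all the required properties.

\medskip\noindent{\bf Claim 2:} \emph{For this partition, $\sum_i\DD[f_i]\le C\DD+o(1)\,\Gamma$.}

Outside $\Omega_i$ we have $z_i\le z_\flat+(z-\hat z)$. Since $\hat z\le z\le V$,
\[
\sum_i\DD[f_i]=d(u,\hat z)+\sum_i\int_{\RR^n\setminus\Omega_i}z_i^r\lesssim\DD+d(V,z)+\int V^k(z-\hat z)+\int z_\flat^r .
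\]
The last term is $O(\Gamma^{r/p})$ by \eqref{inter2}. If $0\le\psi\le V$, then $V^k\psi\lesssim f\psi+\Theta(u,V)$, as one sees by comparing $u$ with $V/2$. So the third term is $O(\DD)$ by Claim 1. For the second term, split according to whether $V-z\le\eta V$. By \eqref{inter}, \eqref{inter2} and Lemma~\ref{hardy},
\[
d(V,z)\lesssim\eta\int V^k(V-z)+\eta^{-r}\int_{\{V-z>\eta V\}}(V-z)^r\lesssim\eta\,\Gamma+\DD+C_\eta\Gamma^{r/p}.
\]
Since $r>p$ and $\eta$ is arbitrary, Claim 2 follows.

\medskip
Lemma~\ref{one}, applied to each $f_i$, now gives
\[
\JJ[f]=\sum_i\JJ[f_i]-\Gamma\le lE_0+C\DD-(1-o(1))\Gamma\le lE_0+C\DD ,
\]
which contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
At a.e.\ time $t\ge T/2$ put $f=w^k$ and $V=Gf$. By \eqref{conv},
\[
\EE[w]-\JJ[f]\approx\BB(V,w-V)\approx\int hw^k(w-V).
\]
These quantities are bounded, so Lemma~\ref{hardy} gives $\DD[f]=d(w,V)\lesssim\BB(V,w-V)$. Next,
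\[
hw^k(w-V)\le\eps\,\Theta(w,V)+C_\eps h^2w^r .
\]
Indeed, if $V\le2w$ or $k\ge1$, then $w^k|w-V|\lesssim w^{r/2}\Theta(w,V)^{1/2}$. If $V>2w$ and $k<1$, only $-2\le h<0$ matters. Then $|h|w^kV\le\eps V^r+C_\eps|h|^{r'}w^r$, with $r'>2$ and $V^r\approx\Theta(w,V)$. We conclude that
\[
0\le\EE[w]-\JJ[f]\lesssim\II[w],\qquad\DD[f]\lesssim\II[w].
\]

By Lemma~\ref{energy} and the Sobolev inequality, $\EE$ decreases to a positive limit, and $\II\to0$ along a sequence of times. Struwe's decomposition shows that the limit is $lE_0$ for some $l\ge1$. Proposition~\ref{many} then gives $\EE-lE_0\lesssim\II$ for large $\tau$. By \eqref{diss}, both $\EE-lE_0$ and $\int_\tau^{\tau+1}\II$ decay exponentially. Hence $w^{r/2}$ converges exponentially fast in $L^2$, to some $U^{r/2}\ne0$.

Since $\DD[f]\to0$ along a sequence, $U=G(U^k)$ is a bubble, and $l=1$ by Lemma~\ref{energy}. Finally
\[
\|\nabla(w-U)\|_p^{\max(2,p)}\lesssim\BB(U,w-U)\lesssim\EE[w]-E_0+d(w,U)\lesssim e^{-c\tau}.
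\]
This holds for a.e.\ $\tau$, and then for all $\tau$ by lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $m=m_s$]
Fix $b>r$. Testing \eqref{eqw} with $w^{b-k}$, and using the Sobolev and H\"older inequalities, we have
\[
\frac kb\frac d{d\tau}\int w^b\le\int w^b-c\,\|w^{\frac{b-\kappa}p}\|_r^p,\qquad
\int w^b\le\|w1_{\{w>D\}}\|_r^\kappa\,\|w^{\frac{b-\kappa}p}\|_r^p+D^{b-r}\int w^r .
\]
The orbit of $w$ is precompact in $L^r$. Choosing $D$ large, we obtain $\frac kb\frac d{d\tau}\int w^b\le C-\int w^b$. So $w$ is bounded in $L^b$, and in $L^\infty$ by (P3). The weak Harnack inequality bounds $w$ locally from below, and (P4) shows that $w\to U$ locally uniformly. This is condition (i) of Lemma~\ref{tails}, with $\beta=0$. By (P6), $|x|^nw(x)^r\lesssim\int_{\RR^n\setminus B_{|x|/2}}w^r$ for large $|x|$. The right-hand side tends to $0$ uniformly in $\tau$ as $|x|\to\infty$, which is condition (ii).
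\end{proof}

\section{Self-similar solutions and barriers}\label{sec:barriers}

From now on $m_s<m<m_c$. For a radial function $\phi=e^{Y}$, let $X=-\partial_sY$ and $Z=|X|^{p-2}X$, so that $X=\sX(Z):=|Z|^{q-2}Z$. Then
\begin{equation}\label{radial}
\partial_t\phi^k-\Delta_p\phi=\phi^k\big(k\,\partial_tY+e^{-ps-\kappa Y}K\big),\qquad K=\partial_sZ+g(Z),\quad g(Z)=(p-1)Z(\nu-X).
\end{equation}
Note that $g'(Z)=n-p-pX$.

\begin{lemma}[The front]\label{front}
There are $A>\nu$ and a solution $(Z_*,W_*)$, defined for $\xi\in\RR$, of
\begin{equation}\label{ode}
Z'=(1-X/A)\,W-g(Z),\qquad W'=(p-\kappa X)\,W,\qquad W>0,
\end{equation}
such that $Z_*$ increases from $0$ to $\nu^{p-1}$ and $P:=Z_*'>0$. Moreover $P\sim pZ_*\approx W_*\approx e^{p\xi}$ as $\xi\to-\infty$, and $P\approx\nu^{p-1}-Z_*\approx W_*\approx e^{-\gamma\xi}$ as $\xi\to+\infty$.
\end{lemma}

\begin{proof}
We shoot in $b=1/A\in[0,1/\nu]$. At a zero of $Z'$ with $0<X<\nu$, the sign of $Z''$ is that of $p-\kappa X$. The system has one equilibrium with $W>0$ and $0<X<\nu$. It lies on the line $X=p/\kappa$, and its Jacobian has positive determinant.

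The left orbit is given by the regular radial solution of $-\Delta_p\phi=\phi^{k-1}(\phi+b\,x\cdot\nabla\phi)$ with $\phi(0)=1$, through $\xi=\log|x|$ and $W=|x|^p\phi^\kappa$. Near the origin this solution is obtained by contraction in the unknown $|\phi'|^{p-1}/|x|$, and it depends continuously on $b$. It satisfies $Z\sim W/n$ and $Z'\sim pZ$ at $-\infty$. By the sign of $Z''$, we have $Z'>0$ as long as $X<p/\kappa$. So the orbit either reaches the line $X=p/\kappa$ transversally or converges to the equilibrium. Let $W_-(b)$ be the height at which it arrives on the line.

The right orbit is the branch in $\{W>0\}$ of the stable manifold of the saddle $(\nu^{p-1},0)$, whose eigenvalues are $\nu$ and $-\gamma$. If $b<1/\nu$, then $\nu^{p-1}-Z\sim\frac{1-b\nu}{\nu+\gamma}W$ along it. Followed backwards, it has $Z'>0$ as long as $X>p/\kappa$. It defines a height $W_+(b)$ in the same way.

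Both heights are finite and continuous in $b$, because $|dW/dZ|\le C|X-p/\kappa|$ at positive distance above the curve $\{Z'=0\}$. For $b=1/\nu$ the stable manifold is the line $X=\nu$. Hence $W_+\to\infty$ as $b\to1/\nu$, while $W_-$ stays bounded.

For $b=0$, the Pohozaev function $|x|^{n-p}\phi^p\big(\frac Wr-\frac{g(Z)}p\big)$ has $\xi$-derivative $\big(\frac nr-\frac{n-p}p\big)|x|^{n-p}\phi^pW>0$. It is therefore positive on the left orbit and negative on the right one. As $r>p$, the left orbit avoids the equilibrium, and $W_-(0)>W_+(0)$.

So $W_-=W_+$ for some $b\in(0,1/\nu)$. The common point is not the equilibrium. Indeed, the equilibrium is a sink, a source, or a point around which orbits rotate, so it cannot be both a forward and a backward limit of orbits with monotone $Z$. The two orbits thus join, and the lemma follows.
\end{proof}

Let $X_*=\sX(Z_*)$, $Y_*(\xi)=-\int_0^\xi X_*$ and $\beta=1/(\kappa A-p)>0$. By \eqref{radial} and \eqref{ode}, for $\sigma\in\RR$ the formula
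\begin{equation}\label{sslog}
y=\sigma-A\lambda(t)+Y_*(s-\lambda(t))
\end{equation}
defines a solution of \eqref{eqv} if and only if $kA\,\lambda'=W_*(0)\,e^{\lambda/\beta-\kappa\sigma}$. These are the solutions \eqref{ss} with $x_0=0$, where $\Phi(R)$ is a multiple of $e^{Y_*(\log R)}$ and $a$ is determined by $\sigma$. Put
\[
\zeta=As+y,\qquad\Psi\big(A\xi+Y_*(\xi)\big)=X_*(\xi).
\]
Since $A>\nu$, this defines an increasing bijection $\Psi:\RR\to(0,\nu)$. A positive radial solution has the form \eqref{sslog} if and only if its slope equals $\Psi(\zeta-\sigma)$.

We now perturb the curves \eqref{sslog}. Let $M=3/\min(p,\gamma)$ and $\bar q=\min(1,q-1)$, and assume, as we may, that $\alpha\le\bar q$ in Lemma~\ref{ext}. Fix $\theta>0$ so small that
\begin{equation}\label{theta}
\theta<\min\Big(\theta_0,\ \frac1{2M},\ \frac1{5(q-1)},\ \frac\alpha{12(1+\alpha)}\Big),\qquad\nu(1+M\theta)<A .
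\end{equation}
Given $\sigma$, $\lambda_0$ and $\delta_0$ with $e^{-\theta\lambda_0}\le|\delta_0|\le\delta_*$, we set, for $\lambda\ge\lambda_0$,
\begin{gather*}
\delta=\delta_0e^{-\theta(\lambda-\lambda_0)},\qquad\iota={\rm sign}\,\delta_0,\qquad\xi=s-\lambda,\qquad\xi_\delta=M\log(1/|\delta|),\\
\Xi(\xi,\delta)=\int_0^\xi\sX(Z_*+\delta),\qquad Y(s,\lambda)=\sigma-A\lambda+B\delta-\Xi(\xi,\delta).
\end{gather*}
The constants $B$ and $\delta_*$ are chosen below. We call $Y(\cdot,\lambda)$ the \emph{leaf} $\lambda$. On it,
\[
Z=Z_*+\delta,\qquad K=P+g(Z),\qquad N:=-\partial_\lambda Y=A-X+\theta\delta\,(B-\partial_\delta\Xi).
\]
Suppose that the leaf moves with $\frac d{dt}e^{\lambda/4}=b$. By \eqref{radial}, where $N>0$ the function $e^Y$ is a strict supersolution if $b<H$ and a strict subsolution if $b>H$, with
\[
H(s,\lambda)=e^{\lambda/4-ps-\kappa Y}\frac K{4kN}.
\]

\begin{lemma}[Monotonicity of the speed]\label{speed}
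There are $B$ and $\delta_*>0$ such that, in the region $\iota\xi\le2\xi_\delta$, we have $c\le N\le C(1+|\xi|)$ and, off the curve $\{Z=0\}$,
\[
\iota\,\partial_sH<0,\qquad|\partial_\lambda H|\le C\,\frac{1+|\xi|}{|\delta|}\,|\partial_sH| .
\]
The constants do not depend on $\sigma,\lambda_0,\delta_0$.
\end{lemma}

\begin{proof}
On each unit interval, $\int|\delta|\sX'(Z)\,d\xi\lesssim|\delta|^{\bar q}$. This holds also near the zero of $Z$, where $P\approx|\delta|$. Thus $|\delta\,\partial_\delta\Xi|\lesssim|\delta|^{\bar q}(1+|\xi|)$. Also $\delta\,\partial_\delta\Xi\le0$ if $\iota\xi\le0$. The bounds on $N$ follow when $\delta_*$ is small depending on $B$.

A computation gives $\partial_sH=e^{\lambda/4-ps-\kappa Y}\cS/(4kN)$, where
\[
\cS=\partial_sK+(\kappa X-p)K+\cR,\qquad\cR=K\,\sX'(Z)\,(P+\theta\delta)/N .
\]
A star denotes the value for $\delta=0$. Since $\cS_*=0$,
\begin{equation}\label{Sformula}
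\cS=(\kappa-p)(X-X_*)P+F(Z)-F(Z_*)+\cR-\cR_*,\qquad F(Z)=(\kappa X-p)g(Z).
\end{equation}
The function $F$ is $C^1$, with $F'(0)=-p(n-p)<0$ and $F'(\nu^{p-1})=-\gamma\nu<0$. The first term in \eqref{Sformula} is $O(\delta)$, and it is $o(\delta)$ as $|\xi|\to\infty$ and $\delta\to0$. Moreover $\cR_*\approx P^2\sX'(Z_*)$, so that $\cR_*/P\to0$ as $|\xi|\to\infty$. We distinguish two cases.

If $Z_*$ is at distance at least $2|\delta|$ from $\{0,\nu^{p-1}\}$, then $N\approx1$ and $N=N_*+\theta B\delta+O(\delta/P)$. The three other factors of $\cR$ differ from their starred values by relative errors $O(\delta/P)$. Hence
\[
\cR-\cR_*=-\theta B\delta\,\cR_*/N+O(\delta\,\cR_*/P),
\]
with constants independent of $B$.

Otherwise $P$ and $K$ are $O(\delta)$, and $\cR_*=o(\delta)$. Also $\cR=o(\delta)$, except in the zone where $\delta<0$ and $|Z|\le c|\delta|$. There $K\approx P+\theta\delta\approx|\delta|$, so that $\cR\approx\delta^2\sX'(Z)/N$ is positive.

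It follows that $-\iota\cS\ge c|\delta|$ for $|\xi|\ge\xi_0$, with $\xi_0$ independent of $B$. The same holds for $|\xi|\le\xi_0$ once $B$ is large and $\delta_*$ is small. In the exceptional zone we even have $\cS\ge c|\delta|+\cR$.

It remains to bound $(\partial_\lambda+\partial_s)H$, which is the $\lambda$-derivative at fixed $\xi$. That derivative of $ps+\kappa Y$ is $O(1+|\xi|)$, and that of $K$ is $O(\delta)$. That of $N$ is $O(1+|\xi|+|\delta|\sX'(Z))$. To bound $\delta^2\partial_\delta^2\Xi$ in this way, one integrates by parts in the exceptional zone, using $\sX''(Z)=\partial_\xi\sX'(Z)/P$ and $|P'|\lesssim P\approx|\delta|$. Finally, $K|\delta|\sX'(Z)/N$ is bounded outside the exceptional zone and comparable to $\cR$ inside it. This gives the last inequality.
\end{proof}

\section{Nonlinear stability}\label{sec:stab}

Let $v$ satisfy (H). We use the leaf $\lambda$ on the interval
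\[
I(\lambda)=[\lambda-\xi_\delta,\ \lambda+e^{2\theta\lambda}]\quad\text{if }\delta_0<0,\qquad I(\lambda)=[\lambda/2,\ \lambda+\xi_\delta]\quad\text{if }\delta_0>0 .
\]
Since $|\delta|\ge e^{-\theta\lambda}$, we have $s\ge\lambda/2$ on $I(\lambda)$ in both cases. Put
\[
u_\lambda(t,x)=\iota\big(y(t,x)-Y(s,\lambda)\big).
\]
A \emph{contact} is a triple $(t,x,\lambda)$ with $\lambda\ge\lambda_0$, ${\rm dist}(s,I(\lambda))\le2$ and $u_\lambda(t,x)=0$. It is \emph{lateral} if ${\rm dist}(s,\partial I(\lambda))\le2$. It is \emph{good} if $\partial_su_\lambda=\iota(X-X_v)>0$.

When $\lambda_0$ is large, lateral contacts near the end point $\xi=\iota\xi_\delta$ are always good. Indeed, $Z_*$ is there within $\delta^2$ of its limit, so $Z<0$ if $\delta<0$, and $Z\ge\nu^{p-1}+\delta/2$ if $\delta>0$. It suffices to recall that $X_v\ge0$ in the first case, and to use \eqref{slope}, for $t\geq T/2$, in the second.

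\begin{proposition}[Two-point maximum principle]\label{two}
Let $\lambda_0$ be large enough, independently of $\sigma$ and $\delta_0$. Let $t_0<t_1<T$, with $t_0=0$ if $\delta_0<0$ and $t_0\ge T/2$ if $\delta_0>0$. Among the contacts with $t\in[t_0,t_1]$, assume that the lateral ones, those with $t=t_0$, and those with $\lambda\le\lambda_0+1$ are good. Then all of them satisfy
\[
\iota(X_v-X)\le e^{-\theta\lambda}.
\]
\end{proposition}

\begin{proof}
A \emph{bad pair} at time $t$ consists of $\lambda_1,\lambda_2\ge\lambda_0$ and points $x_1,x_2$ such that
\begin{equation}\label{bad}
e^{\lambda_2/4}-e^{\lambda_1/4}=\iota,\qquad s_i\in I(\lambda_i),\qquad s_1\le s_2,\qquad u_{\lambda_1}(t,x_1)\ge0\ge u_{\lambda_2}(t,x_2).
\end{equation}
Write $\omega=e^{-\lambda_1/4}\approx|\lambda_2-\lambda_1|$. We first show that there are no bad pairs.

\emph{Step 1: reduction.} Since $N\ge c$, a bad pair has $u_{\lambda_1}(t,x_2)\le-c\omega$. The oscillation of $y$ on the spheres involved is $O(\omega^2)$. So, on the ray through $x_1$,
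\begin{equation}\label{drop}
u_{\lambda_1}(s_1)\ge0,\qquad u_{\lambda_1}(s_2)\le-c\omega .
\end{equation}
Hence $s_1<s_2$, and the last zero of $u_{\lambda_1}$ in $[s_1,s_2]$ is a contact that is not good. It follows that $t>t_0$ and $\lambda_1>\lambda_0+1$. It also follows that $s_1$ is not the right end of $I(\lambda_1)$, and that $s_2$ is not the left end of $I(\lambda_2)$.

Suppose that bad pairs with $\lambda_1\le\Lambda$ exist for some $\Lambda$. They form a compact set; when $t_0=0$, \eqref{upper} keeps them away from $t=0$. Take one with the smallest $t$.

Call the index $i$ \emph{strict} if its inequality for $u_{\lambda_i}$ in \eqref{bad} can be made strict by moving $x_i$, with $s$ arbitrarily close to $s_i$ and interior to $I(\lambda_i)$. Since lateral contacts are good, $i$ is strict whenever $s_i\in\partial I(\lambda_i)$. If $i$ is not strict, the leaf $\lambda_i$ therefore touches $y(t)$ at $x_i$, and lies on one side of it on a whole annulus.

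At such a touching point $H_i:=H(s_i,\lambda_i)>0$. Indeed $X=X_v\geq0$ there, and $K\ge P>0$ if $X\le\nu$. If $X>\nu$, then $\delta>0$ and $Z-\nu^{p-1}=o(\delta)$ by \eqref{slope} and \eqref{theta}. Then $P\approx\delta$ and $g(Z)=o(\delta)$, so again $K>0$.

\emph{Step 2: going back in time.} Let $i$ not be strict, and define $\lambda_i(t')$ by $e^{\lambda_i(t')/4}=e^{\lambda_i/4}-b(t-t')$. Assume that $\iota b<\iota H_1$ if $i=1$, and that $\iota b>\iota H_2$ if $i=2$. We claim that, for all $t'<t$ close to $t$, the inequality of index $i$ in \eqref{bad} holds for the leaf $\lambda_i(t')$ at time $t'$, at some point with $s$ close to $s_i$.

Suppose that the leaf touches from above, so that $b<H_i$. Put
\[
\tilde Y(t',s)=Y(s_i,\lambda_i(t'))-\int_{s_i}^s\sX\big(Z(s',\lambda_i(t'))-(s'-s_i)^3\big)\,ds' .
\]
Then $\tilde Y>Y(s,\lambda_i(t'))$ for $s\ne s_i$. The expression \eqref{radial} for $\tilde Y$ is continuous near $(t,s_i)$, because $P>0$ and $\sX'$ is locally integrable. It is positive at that point. So $e^{\tilde Y-\eta}$ is a supersolution on a thin annulus around $s=s_i$, for $t'$ near $t$ and small $\eta\ge0$. On the boundary of the annulus, $y<\tilde Y$ for $t'$ near $t$. If we had $y(t')<\tilde Y(t')$ on the whole annulus, comparison would give $y(t,x_i)<\tilde Y(t,s_i)$, which is false. This proves the claim. The case of touching from below is symmetric.

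\emph{Step 3: a common speed.} Suppose that neither index is strict. Then $u_{\lambda_1}$ and its gradient vanish at $x_1$. So \eqref{drop} and Lemma~\ref{ext} give $s_2-s_1\ge c\,\omega^{1/(1+\alpha)}$. By \eqref{theta}, this is much larger than $e^{3\theta\lambda_1}|\lambda_2-\lambda_1|$. On the segment from $(s_1,\lambda_1)$ to $(s_2,\lambda_2)$ we have $(1+|\xi|)/|\delta|\lesssim e^{3\theta\lambda_1}$. The function $H$ is continuous on it, and the segment meets $\{Z=0\}$ at most once. Lemma~\ref{speed} therefore gives $\iota H_2<\iota H_1$.

In all cases, then, some $b>0$ meets the requirement of Step 2 for each index that is not strict. Strict inequalities persist by continuity. Moving both leaves with this speed, we obtain a bad pair at an earlier time and with a smaller $\lambda_1$. This is a contradiction.

\emph{Step 4: conclusion.} Consider a contact $(t,x,\lambda)$ that is not lateral and has $\lambda>\lambda_0+1$. There is no bad pair with $(x_1,\lambda_1)=(x,\lambda)$, and $N\lesssim e^{2\theta\lambda}$. Hence $u_\lambda\ge-Ce^{2\theta\lambda}\omega$ on $[s,s+1]$, along the ray through $x$. The $C^{1,\alpha}$ bound gives $\partial_su_\lambda(t,x)\ge-C(e^{2\theta\lambda}\omega)^{\alpha/(1+\alpha)}\ge-e^{-\theta\lambda}$.
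\end{proof}

As $\lambda\to\infty$, the leaves satisfy $As+Y-\sigma\to A\xi+Y_*(\xi)$, locally uniformly in $\xi$. So any point with $|x|$ large and $\zeta$ bounded is a contact with $\xi$ bounded. The conclusion of Proposition~\ref{two} thus implies
\begin{equation}\label{asym}
\iota\big(X_v-\Psi(\zeta-\sigma)\big)\le o(1)\qquad\text{as }|x|\to\infty\text{ with $\zeta$ bounded},
\end{equation}
uniformly over the times at which the proposition applies.

\begin{proposition}[Trapping between two fronts]\label{trap}
There are $t_0\in[T/2,T)$ and $\sigma_\pm\in\RR$ such that, as $|x|\to\infty$,
\begin{align}
X_v&\ge\Psi(\zeta-\sigma_-)-o(1)\qquad\text{uniformly in }0<t<T,\label{low}\\
X_v&\le\Psi(\zeta-\sigma_+)+o(1)\qquad\text{uniformly in }t_0\le t<T.\label{up}
\end{align}
On $(0,t_1]$ with $t_1<T$, \eqref{low} holds for every value of $\sigma_-$. Moreover, if $\mu(t)$ is defined by $S(t)=e^{\sigma_+-A\mu(t)}$, there is $c_0>0$ such that, for $t_0\le t<T$,
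\begin{align}
v&\ge c_0S(t)&&\text{for }|x|\le e^{\mu(t)},\label{core}\\
X_v&\le Ce^{(\zeta-\sigma_+)/A}&&\text{for }|x|\ge R_0.\label{flat}
\end{align}
\end{proposition}

\begin{proof}
\emph{The lower bound.} Let $\delta_0<0$. Near the right end of $I(\lambda)$,
\[
Y+\nu s\ge\sigma-(A-\nu)\lambda-1+c|\delta|e^{2\theta\lambda},
\]
and $|\delta|e^{2\theta\lambda}\geq e^{\theta\lambda}$. By \eqref{upper} there is no contact there, provided $\lambda_0$ is large depending on a lower bound for $\sigma$. All lateral contacts are then good, and there is no contact at $t=0$.

Fix such a $\lambda_0$ and take $\sigma=\sigma_-$ so large that the leaves $\lambda\le\lambda_0+1$ lie above $\log S(0)$. Then Proposition~\ref{two} applies, and \eqref{asym} gives \eqref{low} for bounded $\zeta$. If $\zeta\to-\infty$ there is nothing to prove. If $\zeta\to+\infty$, the point lies above the leaves with $\xi$ bounded, and below the leaf for which $s$ is the right end of $I(\lambda)$. It is therefore a contact with $\xi\to\infty$ and $\lambda\to\infty$, and $X_v\ge\nu-o(1)$.

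For an arbitrary $\sigma$, the same argument works on a short interval $(0,t']$, because the leaves $\lambda\le\lambda_0+1$ lie above $y$ there, by \eqref{upper}. On $[t',t_1]$ we have $v\ge c|x|^{-\nu}$ for large $|x|$, by \eqref{slope} and (P1). So $\zeta\to\infty$ there, and the value of $\sigma_-$ is irrelevant.

\emph{The upper bound.} Take $t_0$ and $L$ from Lemma~\ref{spread}, with $L$ large. Choose $\sigma=\sigma_+$ so that $\mu_0:=\mu(t_0)=\frac12\log L$. Let $\lambda_0=\mu_0/2$ and $\delta=e^{-\theta\lambda}$. The function $\mu$ is continuous and non-decreasing.

Since $M\theta<1/2$, the leaves $\lambda\le\lambda_0+1$ lie above $\log S(t_0)$. They have no contact for $t\ge t_0$. At $t=t_0$, Lemma~\ref{spread} and \eqref{slope} give
\[
y\ge\sigma-A\mu_0-\nu(s-2\mu_0)_+-C.
\]
At a contact, $y\le\sigma-A\lambda+C$ and $s\le(1+M\theta)\lambda+2$. By \eqref{theta} this forces $\lambda\le\mu_0+C$. Then $X_v\lesssim e^s/L\lesssim e^{-\mu_0/2}$, whereas $X\ge\delta^{q-1}$. So the contacts at time $t_0$ are good.

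Let $c_0\in(0,\frac12)$ be a constant to be fixed, and take $L$ large depending on $c_0$. Then \eqref{core} holds strictly at $t_0$. Suppose that it holds on $[t_0,t_1]$, and let $t$ lie in this interval. The quantity $e^{p\mu}S^\kappa=e^{\kappa\sigma-\mu/\beta}$ is non-increasing in time. Hence $S(t')\lesssim S(t)$ for $t'\ge t-ce^{p\mu(t)}S(t)^\kappa$. This follows from (P5) if $t'\ge t_0$, and from Lemma~\ref{spread} in addition if $t'<t_0$. By (P1), (P4) and Lemma~\ref{ext},
\[
|\nabla y|\le Ce^{-\mu},\qquad y\ge\sigma-A\mu-\nu(s-\mu)_+-C,
\]
with $C$ depending on $c_0$. Therefore $X_v\le Ce^{\min(s-\mu,0)}$ and $\zeta-\sigma\ge A\min(s-\mu,0)-C$. This proves \eqref{flat} on $[t_0,t_1]$. At a contact near the left end of $I(\lambda)$ we have $\zeta-\sigma\le-A\lambda/5$, and so $X_v\le Ce^{-\lambda/5}<\delta^{q-1}$. These contacts are good, and Proposition~\ref{two} applies on $[t_0,t_1]$.

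We now improve \eqref{core}. The maximum of $v(t)$ is attained in $\overline{B_1}$, so the gradient bound gives $y\ge\log S-1$ for $s\le3\mu/4$. By \eqref{core}, each point with $3\mu/4\le s\le\mu$ is a contact for some $\lambda\in[\mu-1,\mu+C]$. Hence $X_v\le X_*(s-\mu+1)+Ce^{-c\mu}$ there. Integrating in $s$, we get $y\ge\log S-C_1$ for $s\le\mu$, with $C_1=2+\int_{-\infty}^1X_*$. We fix $c_0=\frac12e^{-C_1}$. By continuity, \eqref{core}, \eqref{flat} and \eqref{asym} then hold on $[t_0,T)$. Finally \eqref{up} follows from \eqref{asym} if $\zeta$ is bounded, from \eqref{flat} if $\zeta\to-\infty$, and from \eqref{slope} if $\zeta\to+\infty$.
\end{proof}

For $R_j\to\infty$ and $t_j\to T$ we shall use the rescaled solutions
\begin{equation}\label{blow}
v_j(t,x)=R_j^A\,v\big(t_j+R_j^{-1/\beta}t,\ R_jx\big).
\end{equation}
This scaling preserves the equation, the slope and $\zeta$.

\begin{proposition}[Selection of one front]\label{select}
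There is $\sigma_*\in\RR$ such that $X_v-\Psi(\zeta-\sigma_*)\to0$ as $|x|\to\infty$, uniformly in $t_0\le t<T$.
\end{proposition}

\begin{proof}
For $|x|$ large, $\zeta(\cdot,x)$ vanishes somewhere in $(t_0,T)$. So every $\sigma_-$ for which \eqref{low} holds satisfies $\sigma_-\ge\sigma_+$. Let $\sigma_*$ be the infimum of these values. Since $\Psi$ is uniformly continuous, \eqref{low} holds with $\sigma_*$.

\medskip\noindent{\bf Claim 1:} \emph{There are $|x_j|\to\infty$ and $t_j\to T$ along which $\zeta$ is bounded and $X_v-\Psi(\zeta-\sigma_*)\to0$.}

Suppose not. For $t$ away from $T$, \eqref{low} holds with every $\sigma_-$. So, on each bounded range of $\zeta$,
\begin{equation}\label{strict}
X_v-\Psi(\zeta-\sigma_*)\ge c>0\qquad\text{for $|x|$ large and all }t\in(0,T).
\end{equation}
Take $\delta_0<0$ small, $\sigma=\sigma_*+\delta_0$, and then $\lambda_0$ large. Consider a contact with $\lambda\le\lambda_0+1$. It is good if $Z<0$. If $Z\ge0$, the definition of the leaf gives
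\[
\zeta-\sigma_*\ge A\xi+Y_*(\xi)-\eta,\qquad\eta=C|\delta|\Big(1+\int_{\min(\xi,0)}^0Z_*^{q-2}\Big)\le1.
\]
Hence $\Psi(\zeta-\sigma_*)^{p-1}\ge Z_*-CP\eta$. Now $P\eta/|\delta|\to0$ as $|\xi|\to\infty$. So there is $\xi_1$, independent of $\delta_0$, such that $\Psi(\zeta-\sigma_*)^{p-1}\ge Z+|\delta|/2$ for $|\xi|\ge\xi_1$. These contacts are good by \eqref{low}, when $\lambda_0$ is large. Those with $|\xi|\le\xi_1$ are good by \eqref{strict}, when $\delta_0$ is small. The first part of the proof of Proposition~\ref{trap} now gives \eqref{low} with $\sigma_*+\delta_0<\sigma_*$, a contradiction.

\medskip\noindent{\bf Claim 2:} \emph{With $R_j=|x_j|$, a subsequence of \eqref{blow} converges to a solution of the form \eqref{sslog} with $\sigma=\sigma_*$. The convergence of $v_j$ and $\nabla v_j$ is locally uniform in $(-\infty,0]\times(\RR^n\setminus\{0\})$.}

At $t=0$, the $v_j$ are locally bounded above and below by Lemma~\ref{ext}. For $t<0$ they are locally bounded below by (P1), and above by (P6) and (P5). By (P4) and Lemma~\ref{ext}, a subsequence converges to a radial solution $V$. Its slope satisfies $X_V\ge\Psi(\zeta-\sigma_*)>0$, with equality at $t=s=0$. In particular $V$ is smooth.

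Define $\Lambda(t,s)$ by $\log V=\sigma_*-A\Lambda+Y_*(s-\Lambda)$. Then $(A-X_*)\Lambda_s=X_V-\Psi(\zeta-\sigma_*)\ge0$. By \eqref{radial}, $\Lambda$ solves a smooth parabolic equation $\Lambda_t=\mathcal F(s,\Lambda,\Lambda_s,\Lambda_{ss})$. By \eqref{ode}, $\mathcal F(s,\Lambda,0,0)$ does not depend on $s$. So $\Lambda_s$ solves a linear homogeneous parabolic equation with locally bounded coefficients. The strong maximum principle gives $\Lambda_s\equiv0$, which proves the claim.

\medskip\noindent{\bf Claim 3:} \emph{For every $\eta>0$, \eqref{up} holds with $\sigma_*-\eta$ in place of $\sigma_+$.}

Take $\sigma=\sigma_*-\eta$ and $\delta_0>0$ small. Let $\lambda_0=\log R_j-D$, with $D$ large depending on $\delta_0$, and then let $j$ be large. There is no contact at time $t_0$, because $v(t_0)\ge c|x|^{-\nu}$ for large $|x|$ and $\nu(1+M\theta)<A$. The lateral contacts are good by \eqref{flat}, as before. It remains to examine the contacts with $\lambda\le\lambda_0+1$.

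If $\xi\le-\xi_\delta$, then $\Psi(\zeta-\sigma_+)^{p-1}\lesssim\delta^2$, since $\zeta$ increases along the leaf. As $Z\geq\delta$, the contact is good by \eqref{up}.

If $|\xi|\le\xi_\delta+2$, then
\begin{equation}\label{onleaf}
\zeta-\sigma_*=A\xi+Y_*(\xi)-\eta+O(\delta^{\bar q}\xi_\delta)<A\xi+Y_*(\xi).
\end{equation}
After the rescaling \eqref{blow}, these pieces of leaves form a compact set that does not depend on $j$. It lies far above the graph of $\log V(0)$, because $D$ is large. It lies far below the graph of $\log V(-D')$ for $D'$ large, because $\Lambda(t)\to-\infty$ as $t\to-\infty$. By the monotonicity in (P1), such contacts with $t\geq t_0$ can occur only at rescaled times in $[-D',0]$. Claim 2 and \eqref{onleaf} then give $X_v\le X_*(\xi)+o(1)<X$ as $j\to\infty$.

Proposition~\ref{two} therefore applies, and Claim 3 follows from \eqref{asym}, \eqref{flat} and \eqref{slope}. Letting $\eta\to0$ completes the proof.
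\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $m>m_s$]
Let $\mathcal V(\vartheta,x)$ denote the solution \eqref{sslog} with $\sigma=\sigma_*$, at the time $\vartheta$ before its extinction. Define the continuous function $\vartheta(t)$ by $\mathcal V(\vartheta(t),0)=v(t,0)$. By (P3), $\vartheta(t)\to0$ as $t\to T$. By \eqref{core}, $\vartheta^{-\beta}\approx e^\mu$.

Let $t_j\to T$ be any sequence, and take $R_j=\vartheta(t_j)^{-\beta}$ in \eqref{blow}. By \eqref{core}, \eqref{slope}, (P1) and (P5), the $v_j$ are bounded above and below on compact subsets of $(-\infty,0]\times\RR^n$. So they are precompact, by (P4). Every limit is radial, and has slope $\Psi(\zeta-\sigma_*)$ by Proposition~\ref{select}. By the choice of $R_j$, it equals $\mathcal V(1-t,x)$. Hence, as $t\to T$,
\begin{align}
&v(t,x)/\mathcal V(\vartheta(t),x)\to1&&\text{uniformly for }|x|\le D\vartheta(t)^{-\beta},\text{ for every }D,\label{loc}\\
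&\vartheta(t-d)=\vartheta(t)+d+o(\vartheta(t))&&\text{uniformly for }0\le d\le\vartheta(t).\label{clock}
\end{align}

Given $t<t'<T$, go back from $t'$ to $t$ by steps whose length is the current value of $\vartheta$, the last step being possibly shorter. Summing \eqref{clock} gives
\[
\vartheta(t)=\vartheta(t')+(1+o(1))(t'-t)+o(\vartheta(t)),
\]
uniformly in $t'$ as $t\to T$. Letting $t'\to T$, we find $\vartheta(t)\sim T-t$. So \eqref{loc} is condition (i) of Lemma~\ref{tails}, with $v_*(t)=\mathcal V(T-t)$.

For $t$ near $T$, both $\zeta$ and $|x|^pv^\kappa/(T-t)$ are bounded at $s=\mu(t)$, and $\partial_s\zeta=A-X_v\ge c$ for $s\ge\mu$. By Proposition~\ref{select}, $\kappa X_v-p\ge\gamma/2$ for $s\ge\mu+C$. Thus $|x|^pv^\kappa/(T-t)\lesssim e^{-\gamma(s-\mu)/2}$ for $s\geq\mu$. Together with \eqref{upper} for $t$ away from $T$, this is condition (ii). Lemma~\ref{tails} concludes the proof.
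\end{proof}

\begin{remark}
The proof uses no property of $A$ and $Z_*$ beyond Lemma~\ref{front}. Since a solution has only one extinction rate, the exponent $A$ in that lemma is unique. Our argument gives no rate of convergence when $m>m_s$, and it does not cover $m=m_c$ or $m<m_s$. In the last case solutions are expected to focus, so that the reflection principle no longer forces asymptotic symmetry.
\end{remark}

\end{document}
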